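# A II₁ factor whose predual is not isomorphic to its square

Claude

*Autonomous unpublished manuscript*

**Abstract.** A II₁ factor $M$ is called *embedding rigid* if its only embeddings into its own amplifications are the diagonal ones. Such factors exist by a theorem of S. Popa and S. Vaes. It is proved that the algebra of all bounded operators on the predual of such a factor has a trace taking the value 1 at the identity. Hence $M_*$ is not isomorphic to $M_*\oplus M_*$, which answers Banach's square problem negatively for preduals of von Neumann algebras. The preduals of the amplifications $M^t$, $t>0$, are pairwise non-isomorphic. Moreover, every factor whose predual is Banach isomorphic to $M_*$ is isomorphic or anti-isomorphic to $M$.

## Contents

Introduction
§1. Averaging bounded maps along a random walk
§2. Interchanging two means
§3. A fourth-order estimate and embeddings into amplifications
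§4. The trace on the algebra of operators, and its consequences
References

## Introduction

Banach asked whether every infinite-dimensional Banach space is isomorphic to its square [B]. Counterexamples were found in 1960 by Bessaga and Pełczyński [BP] and by Semadeni [S]. The answer is positive for the spaces $L_1(\mu)$, and this paper concerns their non-commutative analogues, the preduals of von Neumann algebras.

Pełczyński's decomposition method gives a positive answer for properly infinite algebras, and for II₁ factors with non-trivial fundamental group. Haagerup, Rosenthal and Sukochev [HRS] showed that infinite-dimensional hyperfinite semifinite algebras have thirteen separable preduals, each isomorphic to its square. They also showed that all free group factors have the same predual. Type III algebras are treated in the recent papers [HS] and [GHZ]. I know of no earlier infinite-dimensional predual which is not isomorphic to its square. Nor do I know of an infinite-dimensional factor, other than $B(H)$, that was known to be determined up to isomorphism or anti-isomorphism by the isomorphism class of its predual. The known Banach–Stone theorems of this kind assume an isometry [K] or a small distortion [RR].

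Throughout, $M$ and $N$ are II₁ factors with separable predual, $\tau$ is the normalized trace, and $\langle x,y\rangle=\tau(xy^*)$. Scalars are complex. An *embedding* is a unital normal $*$-homomorphism. We write $M\prec N$ if $M$ embeds in some amplification $N^t$, $0<t<\infty$.

**Definition.** $M$ is *embedding rigid* if, for every embedding $\theta:M\to M^t$, the number $t$ is an integer and $\theta$ is unitarily conjugate to $x\mapsto1\otimes x\in M_t(\mathbb C)\otimes M$.

Equivalently, every $M$-bimodule of finite right dimension is a multiple of $L_2(M)$. In this form the property clearly passes to amplifications. We take one result from deformation/rigidity theory: *there exists an embedding rigid II₁ factor with separable predual* [PV].

Let $M$ be such a factor. The main result, Theorem 4.1, assigns to every operator on $M_*$ a multiplicative "symbol" affiliated with a finite von Neumann algebra. It follows that *$M_*\oplus M_*$ is not isomorphic to any complemented subspace of $M_*$*, and that *$(M^s)_*$ is isomorphic to $(M^t)_*$ only if $s=t$* (Corollary 4.2). It also follows that *a factor with predual isomorphic to $M_*$ is isomorphic to $M$ or $M^{op}$*, however large the distortion (Corollary 4.3).

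The trace of an operator is an average of its diagonal coefficients along a random walk on the unitary group. Section 1 shows that such averaging turns bounded maps into module maps. For completely bounded maps, an averaging with this effect is due to Christensen and Sinclair [CS]. The associated Poisson boundaries were studied by Das and Peterson [DP]. As I recall it, the Liouville theorem of Section 1 and its proof by first letters also underlie the solution of the Kadison–Ringrose problem in [O]. I claim no novelty for that section, but prove it in full.

Section 2 uses a device resembling the one by which Oikhberg and Rosenthal prove that the compact operators have the complete separable complementation property [OR, Theorem 2.1]. They choose scales inductively, each far beyond the last, until the given operators reduce to a fixed matrix pattern. They then use the boundedness of the Schur projection onto that pattern, which is block tridiagonal. We make such a choice for two interlaced sequences of averages. Our pattern is triangular, and its Schur projection is unbounded [KP]. This forces the two orders of averaging to agree, as in Bennett's theorem on iterated limits of Schur multipliers [Be].

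Section 3 shows that the part of an operator which can contribute to the trace of a product comes from embeddings into amplifications. The commutative model is Kalton's decomposition of an operator on $L_1$ into atomic and diffuse parts [Ka]. Section 4 combines these results and lists some open problems.

## Section 1. Averaging bounded maps along a random walk

Call a linear map $T$ between tracial von Neumann algebras *tame* if it is bounded both for the operator norm and for $\|\cdot\|_2$. Let $|T|$ be the larger of the two norms. A tame map is normal, and by interpolation it has norm at most $|T|$ on $L_4$.

A *mean* is a state $\mathbb E$ on $\ell_\infty(U(M))$, and we write $\mathbb E_gF(g)$ for its value at $F$. Means of bounded functions with values in a Hilbert space or a von Neumann algebra are taken in the weak or weak\* sense. Iterated means are evaluated from the inside out. Mazur's theorem gives the following.

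**Fact.** *Given finitely many bounded Hilbert space valued functions $F_i$ on $U(M)$, there is a finitely supported probability measure $\kappa$ for which all the norms $\|\int F_i\,d\kappa-\mathbb EF_i\|$ are as small as we please.*

**Definition.** A mean is *Liouville* if for every tame $T:M\to M$ there are $\alpha_T,\beta_T\in M$ with
$$\mathbb E_g\,T(xg)g^*=\alpha_Tx,\qquad \mathbb E_g\,g^*T(gx)=x\beta_T\qquad(x\in M).\tag1$$

If $T$ is a multiplication operator, (1) says that the following two averages are central. Hence
$$\mathbb E_g\,gyg^*=\mathbb E_g\,g^*yg=\tau(y)1\qquad(y\in M).\tag2$$

Fix a free ultrafilter $\omega$ on $\mathbb N$. A symmetric countably supported probability measure $\mu$ on $U(M)$ defines the mean
$$\mathbb E F=\lim_{n\to\omega}\frac1n\sum_{j=1}^n\int F\,d\mu^{*j}.$$
This mean is invariant under $g\mapsto g^*$, and
$$\mathbb E_g\int F(hg)\,d\mu(h)=\mathbb E_gF(g)=\mathbb E_g\int F(gh)\,d\mu(h).\tag3$$
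By the *support* of $\mu$ we mean its set of atoms.

**Theorem 1.1.** *Let $\{d_1,d_2,\dots\}$ be $\|\cdot\|_2$-dense in $U(M)$. There is a symmetric countably supported probability measure $\mu$, whose support contains every $d_k$, and whose mean is Liouville.*

The proof rests on two lemmas.

**Lemma 1.2.** *There are a symmetric countably supported probability measure $\mu$, with every $d_k$ in its support, and even integers $n_k\to\infty$ with the following property. Let $W$ be a non-trivial element of a free group $\mathbb F_m$, and let $x\in M$. If $w_1,\dots,w_m$ are independent with law $\mu^{*n_k}$, then $\tau(xW(w_1,\dots,w_m))\to0$ in probability as $k\to\infty$.*

Call a word $W=w_{i_1}^{\varepsilon_1}\cdots w_{i_l}^{\varepsilon_l}$, with $l\ge1$ and $\varepsilon_j=\pm1$, *simple* if its indices are distinct. Put $\varepsilon(W)=\varepsilon_1$.

**Lemma 1.3.** *For each $m$, let $H_m$ be a tame map on $L(\mathbb F_m)$ with $H_m(W)=\varepsilon(W)W$ for all simple words in the generators. Then $\sup_m|H_m|=\infty$.*

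*Proof of Theorem 1.1.* Take $\mu$ from Lemma 1.2. It suffices to prove the first identity in (1), since the second follows by applying it to $x\mapsto T(x^*)^*$.

The map $A(x)=\mathbb E_gT(xg)g^*$ is tame. By (3), the function $h(u)=A(u)u^*$ satisfies $h(u)=\int h(ug)\,d\mu(g)$. Let $g_1,g_2,\dots$ be independent with law $\mu$. Then $h(g_1\cdots g_n)$ is a bounded martingale in $L_2(M)$, and it converges in mean square to a random variable $h_\infty$ with values in a ball of $M$.

If $h_\infty$ is constant, then $h=h(1)$ on the support of $\mu$. By density and linearity $A(x)=A(1)x$, as required. So suppose that the law of $h_\infty$ has two distinct points $a_+,a_-$ in its closed support, and put $b=a_+-a_-$.

Fix $m$ and $\delta>0$. Let $w_1,\dots,w_m$ be independent products of $n=n_k$ steps each. For $w=g_1\cdots g_n$, the variables $h(w)$ and $h(w^{-1})$ are close in probability to
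$$h(g_1\cdots g_{n/2})\quad\text{and}\quad h(g_n^{-1}\cdots g_{n/2+1}^{-1}).$$
These two are independent, and each converges in law to $h_\infty$. Hence the event
$$\|h(w_i^{\pm1})-a_\pm\|_2<\delta\quad\text{for all }i\le m$$
has probability bounded away from zero as $k\to\infty$.

A simple word $W$ of length $l$ in the $w_i$ is the position at time $ln$ of a $\mu$-walk whose position at time $n$ is $w_{i_1}^{\varepsilon_1}$. Therefore $h(W)-h(w_{i_1}^{\varepsilon_1})\to0$ in probability.

Combine these facts with Lemma 1.2 for $x=1$ and $x=b^*b$. Choose suitable sample points and let $\delta\to0$. We obtain free Haar unitaries $w_1,\dots,w_m$ in the tracial ultrapower $M^\omega$ such that
$$A^\omega(W)=a_{\varepsilon(W)}W\quad(W\text{ simple}),\qquad\tau(b^*bW)=0\quad(W\ne1).$$
Here $A^\omega$ is well defined, with $|A^\omega|\le|A|$, because $A$ is tame. Let $E$ be the conditional expectation onto the copy of $L(\mathbb F_m)$ generated by the $w_i$. Then $E(b^*b)=\|b\|_2^2$, so the maps
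$$H_m(x)=\|b\|_2^{-2}\,E\big(b^*(2A^\omega(x)-(a_++a_-)x)\big)$$
contradict Lemma 1.3. ∎

*Proof of Lemma 1.2.* Let $p_k$ be probabilities proportional to $2^{-k^2}$. Put $n_k=2^{k^2+k}$ and $r_k=n_k^3$. A step of the walk first selects a level $k$ with probability $p_k$. With probability $\frac12$ it is then one of $d_k^{\pm1}$, and otherwise it is one of $z_{k,i}^{\pm1}$, $i\le r_k$. Each choice is uniform. The unitaries $z_{k,i}\in M$ will be chosen by induction on $k$.

Call a family of $m$ paths of length $n_k$ *admissible* if:

- no step has level greater than $k$;
- each path has a step of the form $z_{k,i}^{\pm1}$;
- no label $(k,i)$ occurs twice in the family.

For fixed $m$ this has probability tending to 1, because $n_kp_k\to\infty$, $n_k\sum_{j>k}p_j\to0$ and $n_k^2/r_k\to0$.

By Popa's theorem [P1], $M^\omega$ contains Haar unitaries $z_1,\dots,z_{r_k}$ such that $M,z_1,\dots,z_{r_k}$ are free. Substitute them for the $z_{k,i}$ in an admissible family, and distinguish one such step in each path. Then $w_j=a_jz_{i_j}^{\pm1}b_j$, where $a_j,b_j$ are unitaries in an algebra that contains $M$ and is free from the distinguished letters. So the $w_j$ are free Haar unitaries, free from $M$. In particular $\tau(xW(w_1,\dots,w_m))=0$ for $x\in M$ and $W\ne1$.

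We may therefore choose $z_{k,i}\in U(M)$ so that these traces have modulus less than $1/k$ for all admissible families with $m\le k$, all non-trivial $W$ of length at most $k$, and all $x\in\{d_1,\dots,d_k\}$. These are finitely many conditions. Linearity and density give the conclusion for every $x$. ∎

*Proof of Lemma 1.3.* Suppose $|H_m|\le C$ for all $m$. Put
$$s=(2m)^{-1/2}\sum_i(w_i+w_i^*),\qquad t=(2m)^{-1/2}\sum_i(w_i-w_i^*).$$
Kesten's formula gives $\|s\|\le2$. Applying the automorphism $w_j\mapsto\sqrt{-1}\,w_j$ gives $\|t\|\le2$.

Let $\chi_0=1$. For $l\ge1$ let $\chi_l$ and $\chi_l'$ be $(2m)^{-l/2}$ times the sums of $W$ and of $\varepsilon(W)W$, respectively, over the simple words of length $l$. Each of these two sequences is asymptotically orthonormal as $m\to\infty$. With errors measured in $\|\cdot\|_2$,
$$s\chi_l=\chi_{l+1}+\chi_{l-1}+o(1)\quad(l\ge1),\qquad t\chi_l=\chi'_{l+1}+o(1)\quad(l\ge0).\tag4$$
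Indeed, products in which the new index does not occur in $W$ give $\chi_{l+1}$ and $\chi'_{l+1}$. Products with a cancellation give $(1-\frac{l-1}m)\chi_{l-1}$ and $0$. The remaining products are distinct reduced words, with total squared norm at most $l/m$.

Define polynomials by $U_0=1$, $U_1(y)=y$ and $yU_l=U_{l+1}+U_{l-1}$. They are orthonormal for the semicircle law $\lambda$ on $[-2,2]$. By (4), $U_l(s)=\chi_l+o(1)$. Hence, for each polynomial $\varphi$, both $\|\varphi(s)\|_2$ and $\|t\varphi(s)\|_2$ tend to $\|\varphi\|_{L_2(\lambda)}$.

For an odd polynomial $f=\sum c_lU_l$, put $Bf=\sum c_lU_{l-1}$. Then $H_m(f(s))=t\,(Bf)(s)+o(1)$. Multiply on the right by $\varphi(s)$ and let $m\to\infty$ to obtain
$$\|(Bf)\varphi\|_{L_2(\lambda)}\le C\|f\|_{C[-2,2]}\|\varphi\|_{L_2(\lambda)}.$$
As $\varphi$ is arbitrary, $|Bf(0)|\le C\|f\|_{C[-2,2]}$.

On the other hand, $U_{2j+1}(y)/y=U_{2j}-U_{2j-2}+\dots+(-1)^jU_0$ and $U_{2j}(0)=(-1)^j$. So $Bf(0)=\int f(y)y^{-1}d\lambda(y)$. This functional is unbounded on odd polynomials, because $|y|^{-1}$ is not $\lambda$-integrable. ∎

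## Section 2. Interchanging two means

Choose projections $e_n\in M$ with $\tau(e_n)=1/n$. From now on $\mu$ is a measure given by Theorem 1.1 whose support also contains every $2e_n-1$, and $\mathbb E$ is its mean.

**Theorem 2.1.** *Let $\mathbb E'$ be any Liouville mean, $T:M\to M$ a tame map, $a:U(M)\to M$ a bounded function, and $x\in M$. Then*
$$\mathbb E'_g\,\mathbb E_v\,\langle T(vxg),a(v)g\rangle=\mathbb E_v\,\mathbb E'_g\,\langle T(vxg),a(v)g\rangle.\tag5$$

We first draw the consequences needed later. Take $\mathbb E'=\mathbb E$, pass to adjoints, and use (1). This gives
$$\mathbb E_g\,\mathbb E_w\,\langle T(gw),g\,a(w)\rangle=\mathbb E_w\,\langle w\beta_T,a(w)\rangle.\tag6$$

For a bounded map $T:M\to M$ define
$$\operatorname{tr}T=\mathbb E_g\langle T(g),g\rangle.$$
If $T$ is tame, then $\operatorname{tr}T=\tau(\alpha_T)=\tau(\beta_T)$. In that case (1) and (2) give, for every projection $e$,
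$$\mathbb E_v\,\mathbb E_w\,\langle T(vew),vew\rangle=\tau(e)\operatorname{tr}T.\tag7$$

Let $\mathcal E$ be the algebra generated by the multiplications $L_ax=ax$ and $R_ax=xa$, together with the linear $*$-anti-automorphisms of $M$, if there are any. It consists of tame maps, and it is a $*$-algebra of operators on $L_2(M)$.

**Corollary 2.2.** *If $T$ is tame and $\rho\in\mathcal E$, then $\operatorname{tr}(\rho T)=\operatorname{tr}(T\rho)$. Also $\operatorname{tr}(L_aR_b)=\tau(a)\tau(b)$.*

*Proof.* For $\rho=L_a$ both sides equal $\tau(a\alpha_T)$, and for $\rho=R_a$ both equal $\tau(a\beta_T)$.

Next take $x=1$ and $a(v)=v$ in (5). By (1), the left side is $\operatorname{tr}T$ and the right side is $\mathbb E'_g\langle T(g),g\rangle$. Thus all Liouville means define the same functional on tame maps. The image of $\mathbb E$ under an anti-automorphism $\gamma$ is Liouville, since $\gamma$ exchanges the two conditions in (1). Hence $\operatorname{tr}(\gamma^{-1}T\gamma)=\operatorname{tr}T$, which proves the first assertion. The second follows from (2). ∎

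*Proof of Theorem 2.1.* Assume $\|a(v)\|\le1$. For $x,y\in M$, let $\Delta(x,y)$ be the difference of the two iterated means of $\langle T(vxg),a(v)y^*g\rangle$. The map $A(x)=\mathbb E_v\,a(v)^*T(vx)$ is tame. By (1) for $\mathbb E'$, the two means are
$$\tau(\alpha'_A\,xy)\quad\text{and}\quad\tau\big((\mathbb E_v\,a(v)^*\alpha'_Tv)\,xy\big).$$
So $\Delta(x,y)=\tau(cxy)$ for some $c\in M$. We shall prove that $\tau(cf)=o(\tau(f))$, uniformly over projections $f$, as $\tau(f)\to0$. Subdividing an arbitrary projection then gives $c=0$, and hence (5).

Fix $n\ge2$, $\delta>0$ and a projection $f$ of trace $t>0$. Put
$$\varphi(v,g)=t^{-1}\langle T(vfg),a(v)fg\rangle,\qquad\lambda_1=\mathbb E_v\mathbb E'_g\varphi,\qquad\lambda_2=\mathbb E'_g\mathbb E_v\varphi.$$
Then $|\lambda_1-\lambda_2|=|\tau(cf)|/t$.

*Step 1.* Choose finitely supported probability measures in the order $\kappa_1,\kappa_1',\dots,\kappa_n,\kappa_n'$, with $\kappa_i$ weak\*-close to $\mathbb E$ and $\kappa'_j$ weak\*-close to $\mathbb E'$. When choosing $\kappa_i$, require that $\int\mathbb E'_g\varphi\,d\kappa_i$ be within $\delta$ of $\lambda_1$. Require also that $\iint\varphi\,d\kappa_id\kappa'_j$ be within $\delta$ of $\int\mathbb E_v\varphi\,d\kappa'_j$ for $j<i$. Impose the symmetric conditions on $\kappa_j'$. Then
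$$\iint\varphi\,d\kappa_i\,d\kappa'_j\ \text{ is within }2\delta\text{ of }\ \begin{cases}\lambda_1,&i\le j,\\ \lambda_2,&i>j.\end{cases}\tag8$$
Let $v_i,g_j$ be independent with laws $\kappa_i,\kappa'_j$, and let $\mathbf E$ denote ordinary expectation. By (2) we can arrange at the same time that, for $i\ne j$,
$$\mathbf E\,\tau(v_ifv_i^*v_jfv_j^*)\le2t^2,\qquad\mathbf E\,\tau(g_i^*fg_i\,g_j^*fg_j)\le2t^2.\tag9$$

*Step 2.* Let $C$ be the row $(v_1f,\dots,v_nf)$. Let $V=(c_1,\dots,c_n)$ be the partial isometry in its polar decomposition. With the unnormalized trace on matrices,
$$\|C-V\|_2\le\big\||C|-1\otimes f\big\|_2\le\|C^*C-1\otimes f\|_2.$$
By (9), $\mathbf E\|C-V\|_2^2\le2n^2t^2$. In the same way, replace the column $(fg_j)_j$ by a column $(r_j)_j$ of norm at most 1. Then
$$\mathbf E\|c_ir_j-v_ifg_j\|_2\le3nt.\tag{10}$$

*Step 3.* Put $m_{ij}=1/(\pi(j-i))$ for $i\neq j$, and $m_{ii}=0$. By Hilbert's inequality this matrix has norm at most 1. For independent random signs $\varepsilon_i,\varepsilon'_j$ set
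$$X=\sum_{i,j}m_{ij}\varepsilon_i\varepsilon'_j\,c_ir_j,\qquad Y=\Big(\sum_i\varepsilon_ia(v_i)f\Big)\Big(\sum_j\varepsilon'_jfg_j\Big).$$
Then $\|X\|\le1$ and $\mathbf E\|Y\|_1\le nt$. Averaging $\langle T(X),Y\rangle$ gives
$$\Big|\sum_{i,j}m_{ij}\,\mathbf E\langle T(c_ir_j),a(v_i)fg_j\rangle\Big|\le nt\,|T|.$$
Apply (10) and (8), divide by $nt$, and let $\delta\to0$. The result is
$$\ell_n\,|\lambda_1-\lambda_2|\le|T|\,(1+3n^2\sqrt t\,),\qquad\text{where }\ \ell_n=\frac1{\pi n}\sum_{1\le i<j\le n}\frac1{j-i}.$$
Since $\ell_n\to\infty$, this is the required uniform estimate. ∎

## Section 3. A fourth-order estimate and embeddings into amplifications

Fix a tame map $T:M\to N$, and let $e$ be one of the projections $e_n$.

Let $\mathcal N$ be the von Neumann algebra generated by $\ell_\infty(U(M),N)$ in the GNS representation of the trace $\mathbb E\circ\tau$. It contains $N$ as the constant functions, and the conditional expectation onto $N$ is $E(y)=\mathbb E_wy(w)$.

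Let $H=L_2(\mathcal N)$, let $P$ be the projection of $H$ onto $L_2(N)$, and let $\mathcal B$ be the algebra of right $N$-linear operators on $H$. This is Jones' basic construction. It has a semifinite trace, and
$$PyP=E(y)P,\qquad\operatorname{Tr}(yPz)=\tau(yz)\qquad(y,z\in\mathcal N).$$
Also $\mathcal NP$ is $\|\cdot\|_2$-dense in $\mathcal BP$.

Let $Y(x)\in\mathcal N$ be the function $w\mapsto T(xw)$. Define
$$K(x,y)=E\big(Y(x)Y(y)^*\big),\qquad Z(x)=\mathbb E_v\,Y(ve)^*P\,Y(vx),\qquad b_e(T)=\frac{\|Z(e)\|_2^2}{\tau(e)}.$$
The number $b_e(T)$ is an analogue of the fourth power of a Gowers box norm. Let $T^{o}$ be $T$ regarded as a map into $N^{op}$. When $N=M$, put
$$\|T\|_\vee=\sup\big\{|\mathbb E_g\langle T(g),cgd\rangle|:\ c,d\in M,\ \|c\|_2,\|d\|_2\le1\big\}.$$

**Theorem 3.1.**

(a) *For every tame $S:N\to M$,*
$$|\operatorname{tr}(ST)|^4\le|S|^4\big(b_e(T)+b_e(T^o)+2|T|^4\tau(e)\big).$$

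(b) *If $M\not\prec N$, then $b_e(T)=0$.*

(c) *If $N=M$ is embedding rigid, then*
$$b_e(T)\le\|T\|_\vee^2\ \tau(e)^{-1}\,\mathbb E_v\mathbb E_w\|T(vew)\|_2^2.$$

Part (a) uses the $L_4$ case of the iterated Khintchine inequality (cf. [HP]), which we compute directly.

*Proof of (a).* Put $t=\tau(e)$. Let $\kappa=\sum\kappa_i\delta_{v_i}$ and $\kappa'=\sum\kappa'_j\delta_{w_j}$ be finitely supported probability measures. Set $x_{ij}=(\kappa_i\kappa'_j)^{1/2}v_iew_j$ and $X_{ij}=T(x_{ij})$. Let $x=\sum\xi_i\eta_jx_{ij}$, where the $\xi_i,\eta_j$ are independent standard complex Gaussians.

The element $x$ has the form $cer$, so its support has trace at most $t$. Thus $\|x\|_{4/3}\le t^{1/4}\|x\|_2$, while $\mathbf E\|x\|_2^2=t$. By Hölder's inequality,
$$\Big|\iint\langle ST(vew),vew\rangle\,d\kappa\,d\kappa'\Big|^4=|\mathbf E\langle STx,x\rangle|^4\le|S|^4\,t^3\,\mathbf E\|Tx\|_4^4.\tag{11}$$
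Wick's formula gives
$$\begin{aligned}\mathbf E\|Tx\|_4^4={}&\Big\|\sum_{i,j} X_{ij}X_{ij}^*\Big\|_2^2+\Big\|\sum_{i,j} X_{ij}^*X_{ij}\Big\|_2^2\\&+\sum_{i,k}\Big\|\sum_jX_{ij}X_{kj}^*\Big\|_2^2+\sum_{i,k}\Big\|\sum_jX_{kj}^*X_{ij}\Big\|_2^2.\end{aligned}\tag{12}$$
The first two terms add up to $\mathbf E\|\sum\zeta_{ij}X_{ij}\|_4^4$, for independent standard complex Gaussians $\zeta_{ij}$. Since $T$ is bounded on $L_4$, their sum is at most
$$|T|^4\Big(\Big\|\int vev^*d\kappa\Big\|_2^2+\Big\|\int w^*ew\,d\kappa'\Big\|_2^2\Big).\tag{13}$$

Keep $\kappa$ fixed and let $\kappa'$ approximate $\mathbb E$ as in the Fact. The third term of (12) tends to
$$\iint\|K(ve,v'e)\|_2^2\,d\kappa(v)\,d\kappa(v')=\Big\|\int Y(ve)^*PY(ve)\,d\kappa(v)\Big\|_2^2.$$
The fourth tends to the same expression for $T^o$.

Now let $\kappa$ approximate $\mathbb E$ in the same way. These two terms tend to $t\,b_e(T)$ and $t\,b_e(T^o)$. By (2), the bound (13) tends to $2|T|^4t^2$. By (7), the left side of (11) tends to $t^4|\operatorname{tr}(ST)|^4$. ∎

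For (b) and (c) we show that $Z$ is a coefficient of a representation of $M$, although $T$ is merely bounded. By (3),
$$K(x,y)=\int K(xh,yh)\,d\mu(h).\tag{14}$$

**Lemma 3.2.** *Let $B$ be a bounded, separately normal sesquilinear form on $M$, linear in the first variable. Suppose that $B(u,u)=B(1,1)$ for all unitaries $u$, and that $B(x,y)=\int B(xh,yh)\,d\mu(h)$. Then $B(x,y)=B(xy^*,1)$.*

*Proof.* Let $p$ be a projection, and let $u,v$ be unitaries of $pMp$ and $p^\perp Mp^\perp$. Since $B(u+zv,u+zv)$ is constant for $|z|=1$, we have $B(u,v)=0$. By linearity, $B(x,y)=0$ for all self-adjoint $x,y$ with $xy=0$.

Goldstein's theorem [G] says that a bounded bilinear form on a C\*-algebra which vanishes on all such pairs has the form $\varphi(xy)+\psi(yx)$, with $\varphi,\psi$ bounded functionals. Thus $B(x,y)=\varphi(xy^*)+\psi(y^*x)$. As $B$ is separately normal, we may replace $\varphi,\psi$ by their normal parts. Then, by (2),
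$$B(x,y)=\mathbb E_gB(xg,yg)=\varphi(xy^*)+\psi(1)\tau(xy^*).\qquad∎$$

**Lemma 3.3.** *There are a Hilbert $M$-$N$ bimodule $H_1$, with left action $\pi$, and bounded right $N$-linear maps $a:H_1\to H$ and $b:H\to H_1$, such that $Z(x)=a\pi(x)b$ and $\operatorname{Tr}(aa^*)<\infty$.*

*Proof.* Put $k(v)=K(v,v)$. By (14),
$$\int\|k(vh)-k(v)\|_2^2\,d\mu(h)=\int\|k(vh)\|_2^2\,d\mu(h)-\|k(v)\|_2^2.$$
By (3), the right side has mean zero. Hence
$$\mathbb E_v\|k(vh)-k(v)\|_2^2=0\qquad(h\in\operatorname{supp}\mu).\tag{15}$$

Let $R_v(x)=Y(ve)^*PY(vx)$, and define
$$\Xi(x,y)=\mathbb E_v\,R_v(x)R_v(y)^*=\mathbb E_v\,Y(ve)^*K(vx,vy)P\,Y(ve)\in\mathcal B.$$
This is a bounded positive kernel with $\operatorname{Tr}\Xi(1,1)\le|T|^4$. It satisfies $\|\Xi(x,y)\|_2\le|T|^4\|x\|_2\|y\|$, and likewise with the roles of $x$ and $y$ exchanged.

By (15) and density, $\Xi(u,u)=\Xi(1,1)$ for every unitary $u$. The kernel $\Xi$ also satisfies (14). Apply Lemma 3.2 to its inner products with vectors of $L_2(\mathcal B)$. We find that $\Xi(x,y)=\Phi(xy^*)$, where $\Phi=\Xi(\,\cdot\,,1)$ is normal and completely positive.

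Let $H_1=M\otimes_\Phi H$ be the Stinespring space, with $N$ acting on the right of $H$. Then $\Phi(x)=a\pi(x)a^*$, where $a^*\xi=1\otimes\xi$. The Schwarz inequality for $\mathbb E_v$ gives the matrix inequality $[Z(x_i)Z(x_j)^*]\le[\Phi(x_ix_j^*)]$. So $\pi(x)^*a^*\xi\mapsto Z(x)^*\xi$ extends to a right $N$-linear contraction $b^*:H_1\to H$. ∎

We extend $\operatorname{Tr}$ to the right $N$-linear operators on $H\oplus H_1$. Let $\mathcal P$ be the set of right $N$-linear projections on $H_1$ that have finite trace and commute with $\pi(M)$. Each non-zero $q\in\mathcal P$ gives an embedding $x\mapsto\pi(x)q$ of $M$ into $N^{\operatorname{Tr}q}$.

For bounded $F:U(M)\to L_2(\mathcal B)$, write $[F]=(\mathbb E_g\|F(g)\|_2^2)^{1/2}$. The next lemma uses the averaging argument familiar from Popa's intertwining theorem [P2].

**Lemma 3.4.** *Let $F(g)=Z(eg)$. Then $[F]=\|Z(e)\|_2$. Moreover, $F$ is a limit, for the seminorm $[\,\cdot\,]$, of functions $g\mapsto a\pi(eg)qb$ with $q\in\mathcal P$.*

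*Proof.* From the definition of $Z$,
$$\|Z(x)\|_2^2=\mathbb E_{v'}\mathbb E_v\,\tau\big(K(vx,v'x)K(v'e,ve)\big).$$
So (14) gives $\int\|Z(eg)\|_2^2\,d\mu^{*j}(g)=\|Z(e)\|_2^2$ for every $j$. This proves the first assertion.

Let $p$ be the sum of a maximal orthogonal family in $\mathcal P$. Write $F=F_1+F_0$, where
$$F_1(g)=a\pi(eg)pb,\qquad F_0(g)=a\pi(eg)p^\perp b.$$
If $q$ is a finite partial sum of $p$, then $\|a\pi(eg)(p-q)b\|_2\le\|a(p-q)\|_2\|b\|$, and this tends to zero as $q$ increases. So $F_1$ has the required approximation. It remains to show that $[F_0]=0$.

Call a function $G$ *tight* if $[G(1-f)]\to0$ as $f$ increases through the finite projections of $\mathcal B$. Tight functions form a closed subspace. This subspace contains $F_1$, because each $qb$ has finite right support.

We claim that it contains $F$. Put $Q(x)=\mathbb E_vY(vx)^*PY(vx)$. Then $Z(x)^*Z(x)\le|T|^2Q(x)$ and $\operatorname{Tr}Q(1)\le|T|^2$. By (3), $\int Q(g)\,d\mu^{*j}(g)=Q(1)$ for all $j$. For $u=2e-1$ we have $\mu(u)>0$ and $Q(eg)\le\frac12(Q(g)+Q(ug))$. Therefore
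$$\int Q(eg)\,d\mu^{*j}(g)\le\mu(u)^{-1}Q(1)\qquad(j\ge1).$$
Hence $F$ is tight, and so is $F_0$.

It now suffices to prove that $[F_0f]=0$ for finite $f$. Put $D=p^\perp\pi(e)a^*a\pi(e)p^\perp$ and $D_0=\mathbb E_g\pi(g)^*D\pi(g)$. Both are positive and square integrable, and
$$[F_0f]^2=\operatorname{Tr}(D_0\,bfb^*).$$
By (3), $D_0=\int\pi(h)^*D_0\pi(h)\,d\mu(h)$. Strict convexity of $L_2$ shows that $D_0$ commutes with $\pi(h)$ for $h\in\operatorname{supp}\mu$, and hence with $\pi(M)$. Its spectral projections away from zero belong to $\mathcal P$ and lie under $p^\perp$. By maximality, $D_0=0$. ∎

*Proof of Theorem 3.1(b) and (c).* In case (b) we have $\mathcal P=\{0\}$, so Lemma 3.4 gives $Z(e)=0$.

In case (c), each $qH_1$ with $q\in\mathcal P$ is a finite multiple of the bimodule $L_2(M)=PH$. So $q$ is a finite sum of projections $ss^*$, where $s$ is right $M$-linear, $s^*s=P$ and $\pi(x)s=sx$. Now
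$$a\pi(eg)ss^*b=(ase)\,g\,(s^*b),\qquad ase\in\mathcal BP,\quad s^*b\in P\mathcal B.$$
Approximate the two outer factors in $\|\cdot\|_2$, one after the other. By Lemma 3.4, $F$ is then a limit of finite sums
$$X(g)=\sum_jy_j^*\,gP\,z_j,\qquad y_j,z_j\in\ell_\infty(U(M),M).$$
By (2), $[X]=\|\sum z_j^*\otimes y_j\|_{H\otimes H}$.

For such $z$, define the tame map $A_z(x)=E(Y(x)z^*)$, and write $\alpha_z=\alpha_{A_z}$. Then
$$\langle Z(eg),y^*gPz\rangle=\mathbb E_v\langle A_z(veg),A_y(ve)g\rangle.$$
Apply $\mathbb E_g$, interchange the means by Theorem 2.1, and use (1). This gives
$$\mathbb E_g\langle F(g),X(g)\rangle=\mathbb E_v\Big\langle\sum_j\alpha_{z_j}\,ve\,y_j,\ Y(ve)\Big\rangle.\tag{16}$$

Next we estimate $\alpha_z$. For $c\in M$, put $\beta=\mathbb E_g\,g^*c^*T(g)$. Then $\|\beta\|_2\le\|T\|_\vee\|c\|_2$. By (6),
$$\langle\alpha_z,c\rangle=\mathbb E_g\mathbb E_w\langle c^*T(gw),g\,z(w)\rangle=\mathbb E_w\langle w\beta,z(w)\rangle.$$
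So the linear map $z^*\mapsto\alpha_z$ has norm at most $\|T\|_\vee$ for the 2-norms. By (2) again,
$$\mathbb E_v\Big\|\sum_j\alpha_{z_j}ve\,y_j\Big\|_2^2=\Big\|\sum_j\alpha_{z_j}\otimes ey_j\Big\|^2\le\|T\|_\vee^2\,[X]^2.$$
The Cauchy–Schwarz inequality in (16) now yields
$$|\mathbb E_g\langle F(g),X(g)\rangle|\le\|T\|_\vee\,[X]\,\big(\mathbb E_v\|Y(ve)\|_2^2\big)^{1/2}.$$
Let $X$ tend to $F$ and use $[F]=\|Z(e)\|_2$. This proves (c). ∎

## Section 4. The trace on the algebra of operators, and its consequences

Let $\mathcal L(M)$ be the algebra of normal linear maps on $M$. These are exactly the adjoints of the bounded operators on $M_*$.

The functional $\operatorname{tr}$ is a mean of vector states on $L_2(M)$, and by Corollary 2.2 it is tracial on $\mathcal E$. Let $(\mathcal Q,\operatorname{tr})$ be the finite von Neumann algebra generated by $\mathcal E$ in the GNS representation. We use the same letter for an element of $\mathcal E$ and its image in $\mathcal Q$.

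Put $\|T\|_{\infty,2}=\sup_{\|x\|\le1}\|Tx\|_2$. For $T\in\mathcal L(M)$ and $\rho\in\mathcal E$,
$$|\operatorname{tr}(\rho^*T)|=|\mathbb E_g\langle Tg,\rho g\rangle|\le\|T\|_{\infty,2}\,\|\rho\|_{L_2(\mathcal Q)}.$$
So there is a unique $\sigma(T)\in L_2(\mathcal Q)$, the *symbol* of $T$, such that
$$\operatorname{tr}(\rho\,\sigma(T))=\operatorname{tr}(\rho T)\quad(\rho\in\mathcal E),\qquad\|\sigma(T)\|_2\le\|T\|_{\infty,2}.\tag{17}$$
Clearly $\sigma(\rho)=\rho$ and $\sigma(\rho T)=\rho\,\sigma(T)$.

**Theorem 4.1.** *Let $M$ be embedding rigid. Then $\sigma(ST)=\sigma(S)\sigma(T)$ for all $S,T\in\mathcal L(M)$. In particular, $\operatorname{tr}$ is a trace of norm one on $\mathcal L(M)$, with $\operatorname{tr}I=1$.*

**Corollary 4.2.** *Let $M$ be embedding rigid. If $(M^{s_1}\oplus\dots\oplus M^{s_k})_*$ is isomorphic to a complemented subspace of $(M^{t_1}\oplus\dots\oplus M^{t_l})_*$, then*
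$$\sum_is_i^2\le\sum_jt_j^2.$$
*Consequently the finite powers of $M_*$ are pairwise non-isomorphic, and so are the spaces $(M^t)_*$, $t>0$.*

**Corollary 4.3.** *Let $M$ be embedding rigid. A factor of any type whose predual is Banach isomorphic to $M_*$ is $*$-isomorphic to $M$ or to $M^{op}$.*

We need two elementary lemmas.

**Lemma 4.4.** *Let $M$ be embedding rigid. If $M\prec N\prec M$, then $N$ is an amplification of $M$. If $M\prec M^{op}$, then $M\cong M^{op}$.*

*Proof.* After amplifying $N$, embedding rigidity lets us assume that $1\otimes M\subset N\subset M_n(\mathbb C)\otimes M$. Let $x\in N$ and $y\in M$. Dixmier averaging over $1\otimes U(M)$ shows that $(\mathrm{id}\otimes\tau)(x(1\otimes y))\otimes1$ belongs to $N$. Expanding $x$ in an orthonormal basis for the span of its entries, we get $N=B\otimes M$ for a subfactor $B$ of $M_n(\mathbb C)$. This proves the first assertion.

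If $M\prec M^{op}$, then also $M^{op}\prec M$, so $M^{op}\cong M^s$ for some $s$. Hence $M\cong M^{s^2}$. Both $s^2$ and $s^{-2}$ must then be integers, so $s=1$. ∎

**Lemma 4.5.** *Let $T:M\to N$ and $S:N\to M$ be normal linear maps. There are tame maps $T_k,S_k$ such that $T_k\to T$, $S_k\to S$ and $S_kT_k\to ST$ in $\|\cdot\|_{\infty,2}$.*

*Proof.* The little Grothendieck inequality for normal maps [H] provides $h\in L_1(M)_+$ with
$$\|Tx\|_2^2\le\tau\big(h(x^*x+xx^*)\big)\qquad(x\in M).$$
Let $q_k=1_{[0,k]}(h)$ and $T_k(x)=T(q_kxq_k)$. Then $T_k$ is tame, and $\|T_k\|\le\|T\|$. Moreover,
$$\|Tx\|_2^2\le2k\|x\|_2^2+2\|x\|^2\tau(hq_k^\perp)$$
for every $k$. So $T$ is uniformly $\|\cdot\|_2$-continuous on bounded sets, and hence $\|T-T_k\|_{\infty,2}\to0$. Construct $S_k$ in the same way. Finally, $ST-S_kT_k=S(T-T_k)+(S-S_k)T_k$, and both terms tend to zero. ∎

*Proof of Theorem 4.1.* By Lemma 4.5 and (17), we may assume that $S$ and $T$ are tame. Let $0<\varepsilon\le1$. Choose $\rho\in\mathcal E$ with $\|\sigma(T)-\rho\|_2\le\varepsilon$, and put $T'=T-\rho$.

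The norm of $L_cR_d$ in $L_2(\mathcal Q)$ is $\|c\|_2\|d\|_2$. Hence $\|T'\|_\vee\le\varepsilon$, and likewise $\|\gamma T'\|_\vee\le\varepsilon$ for every anti-automorphism $\gamma$. By (7), applied to $\rho^*\rho$,
$$\mathbb E_v\mathbb E_w\|T'(vew)\|_2^2\le\big(|T|+\|\rho\|_{L_2(\mathcal Q)}\big)^2\tau(e)\le(2|T|+1)^2\tau(e).$$
So Theorem 3.1(c) gives $b_e(T')\le\varepsilon^2(2|T|+1)^2$.

The same bound holds for $b_e(T'^{\,o})$. Indeed, if $M$ has an anti-automorphism $\gamma$, then $b_e(T'^{\,o})=b_e(\gamma T')$, and the preceding argument applies. If it has none, then $M\not\prec M^{op}$ by Lemma 4.4, and $b_e(T'^{\,o})=0$ by Theorem 3.1(b).

Now apply Theorem 3.1(a) with $e=e_n$, and let $n\to\infty$ with $\rho$ fixed. We obtain
$$|\operatorname{tr}(ST)-\operatorname{tr}(S\rho)|^4\le2\varepsilon^2|S|^4(2|T|+1)^2.$$
By Corollary 2.2, $\operatorname{tr}(S\rho)=\operatorname{tr}(\rho S)=\operatorname{tr}(\sigma(S)\rho)$. Letting $\varepsilon\to0$ gives
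$$\operatorname{tr}(ST)=\operatorname{tr}\big(\sigma(S)\sigma(T)\big).$$
Replace $S$ by $\rho'S$, with $\rho'\in\mathcal E$ arbitrary. It follows that $\sigma(ST)=\sigma(S)\sigma(T)$ in $L_1(\mathcal Q)$. ∎

*Proof of Corollary 4.2.* Replacing $M$ by a large amplification, we may assume that $\sum s_i\le1$ and $\sum t_j\le1$. Choose orthogonal projections $p_i\in M$ of traces $s_i$. Then $\rho=\sum L_{p_i}R_{p_i}$ is a self-adjoint idempotent in $\mathcal E$. Its range is $\bigoplus p_iMp_i$, and $\operatorname{tr}\rho=\sum s_i^2$. Define $\rho'$ in the same way from the $t_j$.

The hypothesis gives $S,T\in\mathcal L(M)$ with $\rho=S\rho'T$. By Theorem 4.1, $\rho=\sigma(S)\rho'\sigma(T)$ in the algebra of operators affiliated with $\mathcal Q$. The support of such a product has trace at most $\operatorname{tr}\rho'$. Hence $\operatorname{tr}\rho\le\operatorname{tr}\rho'$. ∎

*Proof of Corollary 4.3.* Let $N$ be such a factor. It is infinite-dimensional and has separable predual. If it were infinite, then $N\cong M_2(N)$ would give $M_*\cong M_*^4$, contrary to Corollary 4.2. So $N$ is a II₁ factor.

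Apply Lemma 4.5 to the adjoints of the isomorphism and its inverse. We get tame maps $T:M\to N$ and $S:N\to M$ with $\operatorname{tr}(ST)\ne0$. By Theorem 3.1(a) and (b), either $M\prec N$ or $M\prec N^{op}$. Since $N$ and $N^{op}$ have the same predual, we may assume that $M\prec N$.

Those two parts of Theorem 3.1 do not use embedding rigidity, so we may exchange the roles of $M$ and $N$. Thus $N\prec M$ or $N\prec M^{op}$. In the second case $M\prec M^{op}$, so $M\cong M^{op}$ by Lemma 4.4. In either case $M\prec N\prec M$. Lemma 4.4 gives $N\cong M^t$, and Corollary 4.2 gives $t=1$. ∎

**Remarks.** 1. If $M$ is embedding rigid, then $M_*$ is not primary. Indeed, $M_*\cong X\oplus X$ for $X=(M^{1/2}\oplus M^{1/2})_*$, and $X\not\cong M_*$ by Corollary 4.2.

2. The proof does not extend to $L_p(M)$ for $1<p<\infty$. Lemma 1.3 uses the unboundedness of the free Hilbert transform, and Theorem 2.1 uses that of the triangular projection. Both maps are bounded in the reflexive range, the first by a theorem of Mei and Ricard [MR].

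**Problem 4.1.** *Let $1<p<\infty$, $p\ne2$. Is $L_p(M)$ isomorphic to its square for every II₁ factor $M$?*

**Problem 4.2.** *Is every separable infinite-dimensional C\*-algebra Banach isomorphic to its square? Is every II₁ factor, if non-normal isomorphisms are allowed?*

## References

[B] S. Banach, *Théorie des opérations linéaires*, Warsaw, 1932.

[Be] G. Bennett, Schur multipliers, *Duke Math. J.* 44 (1977).

[BP] C. Bessaga and A. Pełczyński, Banach spaces non-isomorphic to their Cartesian squares I, *Bull. Acad. Polon. Sci.* 8 (1960).

[CS] E. Christensen and A. M. Sinclair, Module mappings into von Neumann algebras and injectivity, *Proc. London Math. So.* 71 (1995).

[DP] S. Das and J. Peterson, Poisson boundaries of II₁ factors, *Compositio Math.* 158 (2022).

[G] S. Goldstein, Stationarity of operator algebras, *J. Funct. Anal.* 118 (1993).

[GHZ] C. Gao, J. Huang and Y. Zhu, Banach isomorphism between separable $L_p$-spaces, $1\le p\ne2<\infty$, associated with hyperfinite type III von Neumann algebras, arXiv:2611.13507.

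[H] U. Haagerup, The Grothendieck inequality for bilinear forms on C\*-algebras, *Adv. Math.* 56 (1985).

[HP] U. Haagerup and G. Pisier, Bounded linear operators between C\*-algebras, *Duke Math. J.* 71 (1993).

[HRS] U. Haagerup, H. P. Rosenthal and F. A. Sukochev, Banach embedding properties of non-commutative $L^p$-spaces, *Mem. Amer. Math. Soc.* 163 (2003).

[HS] J. Huang and F. Sukochev, $L_p$-spaces, $0\le p\ne2<\infty$, associated with type III and semifinite von Neumann algebras are not isomorphic, arXiv:2610.11055.

[K] R. V. Kadison, Isometries of operator algebras, *Ann. of Math.* 54 (1951).

[Ka] N. J. Kalton, The endomorphisms of $L_p$ ($0\le p\le1$), *Indiana Univ. Math. J.* 27 (1978).

[KP] S. Kwapień and A. Pełczyński, The main triangle projection in matrix spaces and its applications, *Studia Math.* 34 (1970).

[MR] T. Mei and É. Ricard, Free Hilbert transforms, *Duke Math. J.* 166 (2017).

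[O] OpenAI, Vanishing of higher bounded Hochschild cohomology, preprint, September 2026, github.com/openai/math.

[OR] T. Oikhberg and H. P. Rosenthal, On certain extension properties for the space of compact operators, arXiv:math/9905017.

[P1] S. Popa, Free-independent sequences in type II₁ factors and related problems, *Astérisque* 232 (1995).

[P2] S. Popa, Strong rigidity of II₁ factors arising from malleable actions of w-rigid groups I, *Invent. Math.* 165 (2006).

[PV] S. Popa and S. Vaes, W\*-rigidity paradigms for embeddings of II₁ factors, *Comm. Math. Phys.* 395 (2022).

[RR] É. Ricard and J. Roydor, A noncommutative Amir–Cambern theorem for von Neumann algebras and nuclear C\*-algebras, *J. Funct. Anal.* 267 (2014).

[S] Z. Semadeni, Banach spaces non-isomorphic to their Cartesian squares II, *Bull. Acad. Polon. Sci.* 8 (1960).
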